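\documentclass{amsart}
\usepackage[margin=2.5cm,a4paper]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}
\usepackage[ruled]{algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{enumerate,hyperref}

\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\core}{core}
\DeclareMathOperator{\comp}{comp}
\DeclareMathOperator{\ex}{exp}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\name}{name}
\DeclareMathOperator{\lev}{lev}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\alg}[1]{\textnormal{\textsf{#1}}}
\newcommand{\lm}{{\vdash}}
\newcommand{\rmk}{{\dashv}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{clm}{Claim}

\begin{document}

\title{Compressed equality testing with a near-linear number of bit operations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A straight-line program (SLP) with $n$ rules can define a string of length $2^{\Omega(n)}$.
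When arithmetic on such lengths is not free, the published algorithms for testing whether two SLPs
define the same string take at least quadratic time in the worst case, with or without randomisation.
We give a Monte Carlo algorithm running in $\Oh(n\log^8 n)$ time on a RAM with $\Oh(\log n)$-bit words.
This is optimal up to logarithmic factors.

In the same model we decide fully compressed pattern matching in $\widetilde{\Oh}(n\log (2E))$ time,
where $E$ is the largest exponent of a power occurring in the pattern.
The previous bound, due to Je\.z, has the length of the pattern in place of $E$.

Both results come from a lazy form of recompression.
A rule is left untouched until one of its children is almost used up,
and the phases that it missed are then made up in amortised polylogarithmic time.
\end{abstract}

\maketitle

\section{Introduction}

\subsubsection*{Compression and straight-line programs}
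A \emph{straight-line program} (SLP) is a context-free grammar in which each nonterminal $X$
derives a single string $\val(X)$. SLPs are a standard model of dictionary compression.
They also serve as a data structure for the exponentially long words that arise in word equations,
group theory and verification. The most basic operation in these applications is to test
whether two nonterminals derive the same string.

\subsubsection*{Problem statement}
The input is an SLP with $n$ ordered nonterminals. Each has one rule, either $X\to a$ for a letter $a$,
or $X\to AB$ for earlier nonterminals $A,B$, its \emph{children}.
Two nonterminals $P$ and $T$ are distinguished.
\emph{Equality testing} asks whether $\val(P)=\val(T)$.
\emph{Fully compressed pattern matching} (FCPM) asks whether $\val(P)$ occurs in $\val(T)$.
We write $M=|\val(P)|$. All lengths are at most $2^n$.

\subsubsection*{Previous and related results}
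Polynomial-time equality tests were found by Plandowski~\cite{Pla}, by Hirshfeld, Jerrum and Moller~\cite{HJM},
and implicitly by Mehlhorn, Sundar and Uhrig~\cite{MSU}.
Lifshits~\cite{Lif} solved FCPM with $\Oh(n^3)$ arithmetic operations.
The recompression algorithm of Je\.z~\cite{Jez} takes $\Oh(n\log M)$ time if $M$ fits in a machine word,
and $\Oh(n\log M\log n)$ time with $\Oh(\log n)$-bit words. Since $\log M$ can be $\Omega(n)$, neither bound is subquadratic.

Karp--Rabin fingerprints~\cite{KR} test equality with $\Oh(n)$ arithmetic operations, but on $\Theta(n)$-bit numbers.
Randomised tests were analysed in the logarithmic cost measure by Schmidt-Schau\ss{} and Schnitger~\cite{SS},
and Balaji, Perifel, Shirmohammadi and Worrell~\cite[Theorem~13]{BPSW} give the bound $\widetilde{\Oh}(n^2)$.
Among related results, Ganardi and Gawrychowski~\cite{GG} match an \emph{uncompressed} pattern against an SLP
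in linear time, and Lohrey and Natterer~\cite{LN} recently placed equality testing in $\mathsf{NC}$.

\subsubsection*{Our results and techniques}
In both theorems the machine words have $\Oh(\log n)$ bits, and the error probability is at most $n^{-c}$
for any fixed $c$.

\begin{theorem}\label{thm:eq}
Given an SLP with $n$ rules, a Monte Carlo algorithm partitions its nonterminals into classes deriving equal strings
in $\Oh(n\log^8 n)$ time.
\end{theorem}

\begin{theorem}\label{thm:pm}
Let $E$ be the largest integer such that $u^E$ occurs in $\val(P)$ for some nonempty $u$.
A Monte Carlo algorithm decides whether $\val(P)$ occurs in $\val(T)$ in $n\log(2E)\log^{\Oh(1)}n$ time.
\end{theorem}

The algorithm of Theorem~\ref{thm:eq} never computes the lengths $|\val(X)|$, which together may have $\Omega(n^2)$ bits.
Theorem~\ref{thm:pm} is near-linear whenever $E$ is polynomial in $n$, however long the pattern is.
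We do not remove the factor $\log(2E)$. It pays only for comparing exponents, and some such comparison is part of the problem:
$a^p$ occurs in $a^q$ exactly when $p\le q$.
Unlike the algorithm of~\cite{Jez}, ours are randomised, and the second one only decides whether an occurrence exists.
We have not optimised the powers of $\log n$.

Recompression works in phases, each of which replaces short blocks of letters by new letters, in the same way in all strings.
There may be $\Omega(n)$ phases, and in each of them every rule $X\to AB$ may create a new letter at the border between $A$ and $B$.
We avoid this work by two ideas.

First, the rule \emph{sleeps} until $A$ or $B$ has been almost entirely compressed.
A letter that occurs only at the borders of sleeping rules is \emph{hidden}, and we let it absorb the blocks on both of its sides.
Its further history is then described by two lists, one depending only on $A$ and the other only on $B$,
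so many phases can be skipped at once.

Second, a border may keep producing letters that also occur elsewhere, and these must be identified exactly.
We do so by recursion on dyadic intervals of phases, with memoisation.
A call makes two recursive calls, but we show that, with few exceptions, one of them is trivial or belongs to
a set of $\widetilde{\Oh}(n)$ possible calls. So the number of calls grows additively with the depth of the recursion.

\paragraph{Similar techniques}
Iterated local replacement of blocks goes back to~\cite{MSU,ABR}, and performing it on the rules of an SLP
by popping letters is due to Je\.z~\cite{Jez}.
Describing a string by the blocks removed at its ends is the context-insensitive decomposition used for dynamic strings~\cite{ABR,GKKLS}.
Memoising over intervals of $2^j$ steps resembles Gosper's simulation of cellular automata~\cite{Gos},
and our analysis uses the usual count of light edges in a tree~\cite{ST}.
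The new ingredients are the hidden letters and the bound on the number of calls.

\subsubsection*{Computational model}
We use a RAM with $\Theta(\log n)$-bit words and access to random bits. Input letters fit in a word.
The notation $\widetilde{\Oh}$ hides powers of $\log n$ only.
\emph{With high probability} means with probability at least $1-n^{-c}$, where $c$ can be made arbitrarily large
by adjusting constants. Dictionaries are built from balanced search trees, so a key of $d$ words costs $\Oh(d\log n)$ time.

\subsubsection*{Organisation of the paper}
Section~\ref{sec:toy} describes the compression on explicit strings, and Section~\ref{sec:slp} transfers it to SLPs.
Section~\ref{sec:fast} makes it lazy and proves Theorem~\ref{thm:eq}. Section~\ref{sec:pm} proves Theorem~\ref{thm:pm}.

\section{Toy example: explicit strings}\label{sec:toy}

The input letters have \emph{level} $0$. A letter of level $i+1$ is a symbol $\langle\beta\rangle$,
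where $\beta$ is a nonempty string of letters of level $i$, its \emph{children}.
We write $\ex_s(u)$ for the string obtained by expanding all letters of $u$ down to level $s$.
A \emph{run} is a maximal factor of the form $x^e$, and $e$ is its \emph{exponent}.
A \emph{gap} is the place between two adjacent letters.

Phase $i$ uses a set $V_i$ of \emph{visible} letters of level $i$. All other letters of that level are \emph{hidden}.
The set $V_i$ may depend on earlier phases. Each $x\in V_i$ receives a fresh random bit $\mu(x)$.
A gap with $x$ on its left and $y$ on its right is \emph{kept} if
\[
x,y\in V_i,\qquad x\ne y,\qquad\text{and}\qquad (\mu(x),\mu(y))\ne(0,1).
\]
The kept gaps cut a string $u$ into \emph{blocks} $\beta_1,\dots,\beta_r$, and we set
$\comp_i(u)=\langle\beta_1\rangle\cdots\langle\beta_r\rangle$.
Three facts are immediate.
\begin{itemize}
\item Whether a gap is kept depends only on the two letters next to it.
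\item Of the two gaps between three consecutive runs of visible letters, at least one is kept.
\item Given the earlier phases, each gap is kept with probability at most $3/4$.
\end{itemize}

The first and the last block of a string may change when the string is put into a context, so we set them aside.
Let $\core_0(u)=u$, and let $\core_{i+1}(u)$ be $\comp_i(\core_i(u))$ without its first and last letter
(it is empty if there are at most two letters).
We call $u$ \emph{long at level $i$} if $\core_i(u)$ has at least three runs, and \emph{short} otherwise.
The \emph{height} $\hgt(u)$ is the first level at which $u$ is short. All later cores are empty.

We will choose the sets $V_i$ so that, for all strings of interest,
\begin{equation}\label{eq:vis}
\text{the first three and the last three runs of every core consist of visible letters.}
\end{equation}
Then for $i<\hgt(u)$ the string $\core_i(u)$ has at least two blocks.
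Its first block $L_i(u)$ and its last block $R_i(u)$ each consist of one or two runs of visible letters.
For $h=\hgt(u)$ we have
\begin{equation}\label{eq:dec}
u=\ex_0\bigl(L_0(u)\cdots L_{h-1}(u)\,\core_h(u)\,R_{h-1}(u)\cdots R_0(u)\bigr).
\end{equation}
Since all strings are compressed by the same phases, we obtain the following test.

\begin{lemma}\label{lem:sig}
Two strings satisfying~\eqref{eq:vis} are equal if and only if they have the same height $h$,
the same core at level $h$, and the same lists $(L_i)_{i<h}$ and $(R_i)_{i<h}$.
\end{lemma}

The lists can also be recovered from their concatenation.

\begin{lemma}\label{lem:decode}
Let $s<t\le\hgt(u)$. The string $\ex_s(L_s(u)\cdots L_{t-1}(u))$ determines $L_s(u),\dots,L_{t-1}(u)$.
Symmetrically, $\ex_s(R_{t-1}(u)\cdots R_s(u))$ determines $R_s(u),\dots,R_{t-1}(u)$.
\end{lemma}
\begin{proof}
The string is a prefix of $\core_s(u)$ made of whole blocks. Its first block is $L_s(u)$.
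Applying $\comp_s$ to the rest gives $\ex_{s+1}(L_{s+1}(u)\cdots L_{t-1}(u))$, and we repeat.
\end{proof}

\section{Equality testing for SLPs}\label{sec:slp}

We write $\core_i(X)$ for $\core_i(\val(X))$, and similarly $\hgt(X)$, $L_i(X)$ and $R_i(X)$.
This section defines the whole compression process. The algorithm will compute only a small part of it.

\subsection{Middle words and visible letters}
For a rule $X\to AB$ let $k(X)=\min(\hgt(A),\hgt(B))$. This is the level at which $X$ \emph{wakes up}.
We define the \emph{middle words} $w_i(X)$, starting with $w_0(X)=\epsilon$. Put
\[
a_i=\begin{cases}R_i(A)&\text{if }i<\hgt(A),\\ \core_i(A)&\text{otherwise,}\end{cases}
\qquad
b_i=\begin{cases}L_i(B)&\text{if }i<\hgt(B),\\ \core_i(B)&\text{otherwise.}\end{cases}
\]
The word $w_{i+1}(X)$ is obtained from $\comp_i(a_i\,w_i(X)\,b_i)$ by deleting the first letter if $i\ge\hgt(A)$,
and the last letter if $i\ge\hgt(B)$. Deleting from the empty word does nothing.
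For a rule $X\to a$ we put $k(X)=0$ and let all middle words be empty.

The set $V_0$ consists of all input letters. For $i\ge1$,
\[
V_i=\{\text{letters occurring in $w_i(X)$ for some $X$ with $k(X)\le i$}\}.
\]
This is not circular: the words $w_i(X)$ and the condition $k(X)\le i$ depend only on the phases before $i$.

\begin{lemma}\label{lem:middle}
For every $i$ and every rule $X\to AB$ we have $\core_i(X)=\core_i(A)\,w_i(X)\,\core_i(B)$.
Moreover, all nonterminals satisfy~\eqref{eq:vis}.
\end{lemma}
\begin{proof}
Both claims hold at level $0$. Assume them at level $i$.
If $A$ is long, the gap before $R_i(A)$ is kept. So $\comp_i(\core_i(X))$ begins with
$\langle L_i(A)\rangle\core_{i+1}(A)$, followed by $\comp_i(a_iw_i(X)b_i)$.
If $A$ is short, then $\core_{i+1}(A)$ is empty and $\comp_i(\core_i(X))$ begins directly with $\comp_i(a_iw_i(X)b_i)$.
The same holds at the right end. Deleting the first and last letter gives the first claim at level $i+1$.

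We prove~\eqref{eq:vis} at level $i+1$ by induction on $X$.
If $A$ is long at this level, the first three runs of the cores of $X$ and $A$ use the same letters.
Otherwise $k(X)\le i+1$. The letters of the first three runs then come from the short core of $A$, from $w_{i+1}(X)$,
or from the first three runs of the core of $B$, and all these are visible. The right end is symmetric.
\end{proof}

In particular $a_i$ and $b_i$ consist of visible letters, and every letter of a core of level $i\ge1$ occurs in some middle word.
While $X$ sleeps, that is for $i<k(X)$, we have
\begin{equation}\label{eq:step}
w_{i+1}(X)=\comp_i\bigl(R_i(A)\,w_i(X)\,L_i(B)\bigr).
\end{equation}
So each occurrence of a letter in $w_i(X)$ has a parent in $w_{i+1}(X)$, and for $s\le t\le k(X)$
\begin{equation}\label{eq:unfold}
\ex_s(w_t(X))=\ex_s\bigl(R_{t-1}(A)\cdots R_s(A)\bigr)\;w_s(X)\;\ex_s\bigl(L_s(B)\cdots L_{t-1}(B)\bigr).
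\end{equation}

We call $X$ \emph{active} at level $i$ if $i=k(X)$, or if $i>k(X)$ and $w_i(X)\ne\epsilon$.
For $i>k(X)$ one child has an empty core. If also $w_i(X)=\epsilon$, then all blocks of $a_ib_i$ are deleted, so $w_{i+1}(X)=\epsilon$.
Thus the levels at which $X$ is active form a nonempty interval.
Outside it $X$ \emph{inherits} its end blocks.
Before the interval, $L_i(X)=L_i(A)$ and $R_i(X)=R_i(B)$.
After it, $\core_i(X)$ is the core of a child of maximum height.

\begin{lemma}\label{lem:lists}
Let $I$ be an interval of levels. The number of distinct lists $(R_i(X))_{i\in I}$, over all $X$ that are long throughout $I$,
is at most the number of nonterminals active at some level of $I$. The same holds for $(L_i(X))_{i\in I}$.
\end{lemma}
\begin{proof}
If $X$ is nowhere active in $I$, it inherits the whole list from one child, which is also long throughout $I$. Pass to that child and repeat.
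\end{proof}

\subsection{Lengths of middle words}
Fix sufficiently large powers of two $\Delta=\Theta(\log n)$ and $H=\Theta(n)$, with $H\ge2\Delta$.

\begin{lemma}\label{lem:good}
With high probability the following hold for all $X$ and $i$.
\begin{enumerate}[\upshape(G1)]
\item $\hgt(X)<H$.
\item If $1\le i$ and $i+\Delta\le k(X)$, then all letters of $w_i(X)$ have the same ancestor in $w_{i+\Delta}(X)$.
\item If $i+\Delta\le k(X)$, and some letter of $w_i(X)$ is hidden together with its ancestors at levels $i+1,\dots,i+\Delta-1$,
then $|w_{i+\Delta}(X)|=1$.
\item $X$ is active at no more than $\Delta$ levels.
\item $|w_i(X)|=\Oh(\Delta)$.
\end{enumerate}
\end{lemma}
\begin{proof}
There are at most $n2^n$ gaps in the strings $\val(X)$, and each survives $H-1$ phases with probability at most $(3/4)^{H-1}$.
This gives (G1), and we may restrict attention to levels up to $H$.
Always $|w_{i+1}(X)|\le|w_i(X)|+4$, so $|w_i(X)|\le 4H$ at these levels.
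All union bounds below are therefore over polynomially many events.

For (G2), each gap of $w_i(X)$ survives $\Delta$ phases with probability at most $(3/4)^\Delta$.

For (G3), fix a position in $w_i(X)$. For $j\ge i$ let $Z_j=|w_j(X)|-1$ if $j\le k(X)$ and the ancestors of this position
at levels $i,\dots,j-1$ are hidden. Otherwise let $Z_j=0$.
In~\eqref{eq:step} only the $|w_j(X)|+1$ gaps next to letters of $w_j(X)$ can be kept,
and the two gaps next to a hidden letter are not.
Hence $\mathbb{E}[Z_{j+1}]\le\frac34\mathbb{E}[Z_j]$, and $\Pr[Z_{i+\Delta}>0]\le4H(3/4)^\Delta$.

For (G4), let $j>k(X)$ and suppose, by symmetry, that $\core_j(A)$ is empty.
Then $|w_{j+1}(X)|$ is at most the number of kept gaps of $w_j(X)b_j$ that directly follow a letter of $w_j(X)$.
Indeed, the first block is deleted, and $b_j$ contains at most one kept gap; if it contains one, the last block is deleted too.
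So $|w_j(X)|$ no longer increases, and its expectation shrinks by a factor of $3/4$ per phase.

For (G5), let $\Delta<i\le k(X)$ and apply~\eqref{eq:unfold} to the levels $i-\Delta$ and $i$.
Each of the $2\Delta$ blocks lies under a single letter of $w_i(X)$, and by (G2) so does $w_{i-\Delta}(X)$.
Hence $|w_i(X)|\le2\Delta+1$. For $i\le\Delta$ the claim is clear, and after level $k(X)+1$ the length does not increase.
\end{proof}

From now on we assume (G1)--(G5).

\subsection{Short names}
Choose a random prime $q\in[Q,2Q]$, where $Q$ is a sufficiently large polynomial in $n$.
A string with few runs is \emph{encoded} by listing, for each run, the name of its letter and its exponent modulo $q$.
For each level $i$ take independent random functions $e_i,f_i,g_i$ from encodings to $\mathbb{Z}_q$.
Their values are drawn when first needed and stored in a dictionary.
An input letter is its own name. For a block $\beta$ of level $i$ let
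\[
\name(\langle\beta\rangle)=
\begin{cases}
f_i(u)+\name(x)+g_i(v)&\text{if $\beta=uxv$, where $x$ is hidden and all letters of $uv$ are visible,}\\
e_i(\beta)&\text{otherwise.}
\end{cases}
\]
Hidden letters come only from middle words, which we store letter by letter, so the two cases are easy to tell apart.
For $X$ long throughout an interval $I$ of levels, put
\[
\rho_I(X)=\sum_{i\in I}f_i(R_i(X)),\qquad \lambda_I(X)=\sum_{i\in I}g_i(L_i(X)).
\]

\begin{lemma}\label{lem:names}
With high probability, distinct letters of the same level occurring in cores have distinct names,
distinct short cores of the same level have distinct encodings,
and for every $I$ distinct lists $(R_i(X))_{i\in I}$ have distinct sums $\rho_I(X)$. The same holds for the lists $L_i$ and the sums $\lambda_I$.
\end{lemma}
\begin{proof}
Fix the bits $\mu$, and with them the whole process.
It involves polynomially many letters and lists, and the blocks and short cores have polynomially many distinct exponents.
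A nonzero difference of two exponents has at most $n$ prime factors.
So with high probability distinct exponents stay distinct modulo $q$.

Now proceed by levels. As long as no names have collided, the encoding is injective,
so $e_i,f_i,g_i$ act as independent random functions of the strings themselves.
Unfolding the definition writes the name of a letter of level $i\ge1$ as
\[
e_t(\beta)+\sum_{t<j<i}\bigl(f_j(u_j)+g_j(v_j)\bigr),
\]
and the data $t,\beta,(u_j,v_j)_j$ determine the letter.
So the difference of the names of two distinct letters contains some independent uniform value with coefficient $\pm1$.
It vanishes with probability $1/q$. The same argument applies to the sums, and a union bound finishes the proof.
\end{proof}

We assume this event as well, and identify letters with their names. By Lemma~\ref{lem:sig}, it suffices to compute and sort the \emph{signatures}
\[
\bigl(h,\ \core_h(X),\ \lambda_{[0,h)}(X),\ \rho_{[0,h)}(X)\bigr),\qquad h=\hgt(X).
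\]
Computing all middle words would take $\widetilde{\Oh}(n^2)$ time.

\section{Improving running time}\label{sec:fast}

\subsection{The main loop}
The \emph{head} of a long core consists of its first two runs and the letter of the third. The \emph{tail} is symmetric.
Together with the bits $\mu$ they determine $L_i$ and $R_i$.
By Lemma~\ref{lem:middle}, the head and tail of $X$, or its core if it is short,
can be computed from $w_i(X)$ and the same data for its children.

\begin{algorithm}[H]
\caption{\alg{LazyRecompression}}
\begin{algorithmic}[1]
\For{$i\gets0,\dots,H-1$}
  \State $U\gets$ the nonterminals active at level $i-1$ \Comment{for $i=0$, those with rules $X\to a$}
  \While{$U\ne\emptyset$}
    \State remove the earliest $X$ from $U$
    \If{$X$ has not woken up yet} set $k(X)\gets i$ and compute $w_i(X)$ by $\alg{Wake}(X)$ \EndIf
    \State compute the head and tail of $X$, or its short core
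    \If{$X$ is short for the first time} add to $U$ all nonterminals with child $X$ \EndIf
  \EndWhile
  \State store $V_i$ and draw the bits $\mu$ for it
  \For{each active $X$} compute $w_{i+1}(X)$ and, if $X$ is long, $L_i(X)$ and $R_i(X)$ \EndFor
\EndFor
\end{algorithmic}
\end{algorithm}

A nonterminal that is not in $U$ at level $i$ was inactive at level $i-1$, and none of its children has just become short.
So it neither wakes up nor becomes short at level $i$.
By (G4), each nonterminal is taken from $U$ only $\Oh(\Delta)$ times.

\begin{lemma}\label{lem:access}
Apart from \alg{Wake}, the algorithm can be implemented in $\Oh(n\log^3n)$ time.
Moreover, for completed phases, any of $L_i(X)$, $R_i(X)$, $\lambda_I(X)$ and $\rho_I(X)$ can be retrieved in $\Oh(\log^2n)$ time.
\end{lemma}
\begin{proof}
We describe the left side. Keep a forest on the nonterminals that are currently long.
The roots are the active ones. They store their heads and, once phase $i$ is done, $L_i$ and $\lambda_{[0,i]}$.
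An inactive $X$ points to the child $Y$ from which it inherits its left blocks; the two have the same head.
This edge has weight $\lambda_{[0,i)}(X)-\lambda_{[0,i)}(Y)$, which does not change with $i$ while the edge exists.
So the head and the block of $X$ are those of its root,
and $\lambda_{[0,i]}(X)$ is the value at the root plus the weight of the path.

Initially each $X\to AB$ points to $A$ with weight $0$.
The edge leaving $X$ changes only when $X$ is taken from $U$.
Earlier nonterminals are processed first, so queries about the children of $X$ see updated paths.

Store the Euler tour of each tree in a balanced search tree, with opposite weights on the two traversals of an edge~\cite{Tar}.
Linking a root, cutting an edge, finding the root and summing a path then take $\Oh(\log n)$ worst-case time,
and queries do not write to memory.
To query an earlier phase, keep for every memory cell the list of its past values and search this list by time~\cite{DSST}.
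This costs another factor of $\Oh(\log n)$. Sums over intervals are differences of prefix sums.

Finally, by (G5), processing one nonterminal at one level takes $\Oh(\log^2n)$ time.
\end{proof}

\subsection{Waking up}
An interval $J=[i,\tau)\subseteq[0,H)$ is \emph{dyadic} if $|J|$ is a power of two that divides $i$.
For $X\to AB$ with $\tau\le k(X)$, the \emph{instance} of $X$ on $J$ is the triple
\[
\bigl(w_i(X),\ (R_j(A))_{j\in J},\ (L_j(B))_{j\in J}\bigr).
\]
By~\eqref{eq:step} it determines $w_i(X),\dots,w_\tau(X)$.
By Lemma~\ref{lem:names} it is identified by the \emph{key} $(J,w_i(X),\rho_J(A),\lambda_J(B))$. Let
\[
K(J)=\{\text{letters occurring in $w_i(Y)$ for some $Y$ with $i<k(Y)<\tau$}\}.
\]

\begin{algorithm}[H]
\caption{$\alg{Advance}(X,J,w)$, where $X\to AB$, $J=[i,\tau)$ and $w=w_i(X)$; returns $w_\tau(X)$}
\begin{algorithmic}[1]
\If{$w$ is a single hidden letter and $w\notin K(J)$}
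  \State \Return the letter named $\rho_J(A)+\name(w)+\lambda_J(B)$ \Comment{a \emph{jump}}
\EndIf
\If{a result is stored under the key of this instance} \Return it \EndIf
\If{$|J|\le\Delta$} apply~\eqref{eq:step} for each level of $J$ \label{line:expand}
\Else{} call \alg{Advance} on the lower half of $J$, and then on the upper half \EndIf
\State store the result under the key and \Return it
\end{algorithmic}
\end{algorithm}

The procedure $\alg{Wake}(X)$ splits $[0,k(X))$ into dyadic intervals of decreasing lengths,
following the binary expansion of $k(X)$. It calls \alg{Advance} on them in turn, starting from the empty word.
Then, for each of the $\Oh(\log n)$ dyadic intervals $J=[i,\tau)$ with $i<k(X)<\tau$, it inserts the letters of $w_i(X)$ into $K(J)$.
This word is available, because $i$ is $k(X)$ rounded down to a multiple of $|J|$, and so is an endpoint in the splitting.
When \alg{Advance} is called on $J$, the current level is at least $\tau$, so $K(J)$ is complete.

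To justify the jumps, call a sequence $x_j,x_{j+1},\dots,x_t$ a \emph{hidden chain} if each letter is a child of the next
and $x_j,\dots,x_{t-1}$ are hidden. Here $j<t$ and the indices are the levels.

\begin{lemma}\label{lem:chain}
Let $x_j,\dots,x_t$ be a hidden chain.
\begin{enumerate}[\upshape(a)]
\item If $x_t$ occurs in $w_t(Y)$ and $t\le k(Y)$, then the chain runs through $w_j(Y),\dots,w_t(Y)$, below this occurrence.
\item If $x_t$ is visible, then it occurs in $w_t(Y)$ for some $Y$ with $k(Y)=t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The children of a letter of $w_t(Y)$ lie in $a_{t-1}w_{t-1}(Y)b_{t-1}$, and the letters of $a_{t-1}$ and $b_{t-1}$ are visible.
So a hidden child lies in $w_{t-1}(Y)$, and (a) follows by induction.
In (b), $x_t$ occurs in $w_t(Y)$ for some $Y$ with $k(Y)\le t$. Since $w_{t-1}(Y)$ contains a hidden letter, $k(Y)>t-1$.
\end{proof}

\begin{lemma}
\alg{Advance} returns $w_\tau(X)$.
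\end{lemma}
\begin{proof}
Only the jump needs a proof. If $w_j(X)$ is a single hidden letter $x_j$, then
$w_{j+1}(X)$ is the single letter $x_{j+1}=\langle R_j(A)\,x_j\,L_j(B)\rangle$,
whose name is $f_j(R_j(A))+\name(x_j)+g_j(L_j(B))$.
Suppose that, starting from $x_i=w$, we first reach a visible letter at a level $t<\tau$.
By Lemma~\ref{lem:chain}, $x_i$ occurs in $w_i(Y)$ for some $Y$ with $k(Y)=t$. Then $x_i\in K(J)$, a contradiction.
So $x_i,\dots,x_{\tau-1}$ are all hidden, and the returned name is that of $x_\tau$.
\end{proof}

\subsection{The number of calls}
A call of \alg{Advance} is \emph{expanded} if it reaches line~\ref{line:expand}. Each instance is expanded at most once.
Let $N_\ell$ be the number of expanded calls with $|J|=\ell$. The next lemma is the main step of the proof.

\begin{lemma}\label{lem:count}
For $2\Delta\le\ell\le H$ we have $N_{\ell/2}\le N_\ell+\Oh(n\log^4n)$.
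\end{lemma}
\begin{proof}
Let $J=[i,\tau)$ range over the dyadic intervals of length $\ell$. Write $s=i+\ell/2$ and $\tau'=\tau+\Delta$.
Note that $s\ge i+\Delta$, and that every level lies in at most two of the intervals $[i,\tau']$.

We will define $\Oh(n\log^4n)$ \emph{special} instances of length $\ell/2$ with the following property:
\begin{equation}\label{eq:special}
\text{if $k(X)>\tau'$, then the instance of $X$ on $[i,s)$ or on $[s,\tau)$ is special or leads to a jump.}
\end{equation}
This suffices. \alg{Wake} makes at most $n$ calls of length $\ell/2$ directly.
Each $X$ has at most one $J$ with $\tau\le k(X)\le\tau'$, which accounts for at most $2n$ further calls.
Every other expanded call of length $\ell$ has at most one expanded subcall that is not special.

\smallskip
\emph{Straight instances.}
Call an instance on $[s,\tau)$ \emph{straight} if its middle word is a single hidden letter at every level of $[s,\tau)$.
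We declare special all straight instances that do not lead to a jump.

\begin{clm}
Over all $J$, there are $\Oh(n\Delta)$ such instances.
\end{clm}
Whenever some $w_j(Y)$ is a single hidden letter $x$, draw an edge from $x$ to the letter $x'=w_{j+1}(Y)$.
Here $j<k(Y)$, since $x$ is hidden.
The letter $x'$ determines $x$, which is its only hidden child, and it also determines the two absorbed blocks.
So the edges form a forest directed away from its roots, and a straight instance is determined by its resulting letter of level $\tau$.

A leaf of this forest is visible and has a hidden child. By Lemma~\ref{lem:chain}(b) and (G5), there are $\Oh(n\Delta)$ leaves.
Hence the sum of $\deg(x)-1$ over all non-leaves is $\Oh(n\Delta)$, where $\deg$ is the out-degree.
A straight instance that does not lead to a jump starts in $K([s,\tau))$.
The number of vertices of level $\tau$ reachable from this set is at most
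\[
|K([s,\tau))|+\sum_{x}(\deg(x)-1),
\]
where $x$ ranges over the non-leaves with levels in $[s,\tau)$.
Each nonterminal contributes $\Oh(\Delta)$ letters to at most one of the sets $K([s,\tau))$. Summing over $J$ proves the claim.

\smallskip
\emph{Top letters.}
Let $b(Y)$ be the lowest level of a hidden chain that ends in $w_{k(Y)}(Y)$, or $k(Y)$ if there is no such chain.
Let $\mathcal{T}(J)$ consist of $V_{\tau'}$ and of the letters of $w_{\tau'}(Y)$ for all $Y$ with $b(Y)\in[i,\tau']$.
The levels $\tau'$ are $\ell$ apart, so by (G4) a nonterminal is active at no more than one of them. With (G5) this gives
\begin{equation}\label{eq:tops}
\sum_J|\mathcal{T}(J)|=\Oh(n\Delta).
\end{equation}
Fix $X\to AB$ with $k(X)>\tau'$. By (G2), all letters of $w_\tau(X)$ have the same ancestor $y$ in $w_{\tau'}(X)$.

\begin{clm}
Either $y\in\mathcal{T}(J)$, or the instance of $X$ on $[s,\tau)$ is straight.
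\end{clm}
We may assume that $y$ is hidden. Follow its ancestors in the middle words of $X$ to the first visible one,
which has level at most $k(X)$. By Lemma~\ref{lem:chain}, this chain runs through the middle words of some $Y$ and ends in $w_{k(Y)}(Y)$.
So $y$ occurs in $w_{\tau'}(Y)$ and $b(Y)\le\tau'<k(Y)$. If $b(Y)\ge i$, then $y\in\mathcal{T}(J)$.

Otherwise a hidden chain runs through $w_i(Y),\dots,w_{k(Y)}(Y)$.
By (G3), $w_{\tau'}(Y)$ is a single letter, so this chain passes through $y$.
By Lemma~\ref{lem:chain}(a), its part between level $i$ and $y$ also runs through the middle words of $X$.
Since $s\ge i+\Delta$, property (G3) shows that $w_j(X)$ is a single hidden letter for all $j\in[s,\tau)$. This proves the claim.

\smallskip
It remains to ensure~\eqref{eq:special} when $y\in\mathcal{T}(J)$.
Each block $R_j(A)$ or $L_j(B)$ with $j<\tau'$ lies under a single letter of $w_{\tau'}(X)$. So by~\eqref{eq:unfold},
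\[
\ex_s(y)=u\,w_s(X)\,v,\qquad u=\ex_s\bigl(R_{t-1}(A)\cdots R_s(A)\bigr),\qquad v=\ex_s\bigl(L_s(B)\cdots L_{t'-1}(B)\bigr),
\]
for some $t,t'\in[\tau,\tau']$.
For a string $z$, let $c(z)$ be the number of letters $y'\in\mathcal{T}(J)$ such that $z$ is a prefix of $\ex_s(y')$.
For a prefix $zx$ of $\ex_s(y)$, call the position of its last letter $x$ \emph{light} if $c(zx)\le c(z)/2$.
Since $c\ge1$ on the prefixes of $\ex_s(y)$, this string has $\Oh(\log n)$ light positions.

\smallskip
\emph{Case 1: the displayed occurrence of $w_s(X)$ contains a light position.}
We declare the instance of $X$ on $[s,\tau)$ special.
The letter $y$ and the two ends of the occurrence determine $u$, $w_s(X)$ and $v$.
By Lemma~\ref{lem:decode} they determine the instance.
Both ends are within $\Oh(\Delta)$ of a light position, so each $y$ gives $\Oh(\Delta^2\log n)$ instances.
By~\eqref{eq:tops} the total is $\Oh(n\log^4n)$.

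\smallskip
\emph{Case 2: it contains no light position.}
We declare the instance of $X$ on $[i,s)$ special.
For every $z$, at most one letter $x$ satisfies $c(zx)>c(z)/2$.
So $w_s(X)$ is determined by $u$ and $|w_s(X)|$, while $u$ is determined by $t$ and the list $(R_j(A))_{j\in[i,\tau')}$.
Now apply~\eqref{eq:unfold} to the levels $i$ and $s$.
Given also $|w_i(X)|$, we can read off $w_i(X)$ and $\ex_i(L_i(B)\cdots L_{s-1}(B))$ from $\ex_i(w_s(X))$.
By Lemma~\ref{lem:decode} this determines the instance.

Thus each list $(R_j(A))_{j\in[i,\tau')}$ gives $\Oh(\Delta^3)$ instances.
By Lemma~\ref{lem:lists} and (G4), there are $\Oh(n)$ such lists over all $J$. The total is $\Oh(n\log^3n)$.
\end{proof}

\subsubsection*{Main proof}
\begin{proof}[Proof of Theorem~\ref{thm:eq}]
By (G1), $N_H=0$. So Lemma~\ref{lem:count} gives $N_\ell=\Oh(n\log^5n)$ for all $\ell\ge\Delta$,
and there are $\Oh(n\log^6n)$ calls in total.
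Apart from recursion and direct simulation, each costs $\Oh(\log^2n)$ time by Lemma~\ref{lem:access}.
Direct simulation applies~\eqref{eq:step} at most $\Delta(N_\Delta+n)=\Oh(n\log^6n)$ times, at the same cost each.
The insertions into the sets $K(J)$ take $\Oh(n\log^3n)$ time.
Finally we retrieve the signatures and sort them. The total is $\Oh(n\log^8n)$.

The events of Lemmas~\ref{lem:good} and~\ref{lem:names} hold with high probability.
If the algorithm exceeds its time bound or meets inconsistent data, it stops with an arbitrary answer.
\end{proof}

\section{Pattern matching}\label{sec:pm}

Run \alg{LazyRecompression} and let $h=\hgt(P)$.
We first look for the short string $\core_h(P)$ in the compressed text, and then check the two lists of the pattern.

Consider an occurrence of $\val(P)$ in $\val(T)$.
By induction on $i\le h$, it yields an occurrence of $\core_i(P)$ in $\core_i(T)$ at the corresponding place.
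Indeed, for $i<h$ the kept gaps of $\core_i(P)$ are kept gaps of $\core_i(T)$,
and each next core is the part between the first and the last kept gap.
In particular $T$ is long at all levels below $h$. So if $\hgt(T)<h$ we reject.

Otherwise take new hidden letters $\lm_0$ and $\rmk_0$. For $i<h$ define the hidden letters
$\lm_{i+1}=\langle\lm_i\,L_i(T)\rangle$ and $\rmk_{i+1}=\langle R_i(T)\,\rmk_i\rangle$, and let
\[
S=\lm_h\,\core_h(T)\,\rmk_h .
\]
Then $\ex_i(S)=\lm_i\core_i(T)\rmk_i$, and $\ex_{i+1}(S)=\comp_i(\ex_i(S))$ for $i<h$.
By~\eqref{eq:dec}, the pattern occurs in the text if and only if $S=u\,\core_h(P)\,v$ for some $u,v$ such that
\begin{equation}\label{eq:ends}
\ex_0(u)\text{ ends with }\ex_0\bigl(L_0(P)\cdots L_{h-1}(P)\bigr)
\end{equation}
and $v$ satisfies the symmetric condition.

\subsection{Checking the ends}
We describe the left end. Let $t_1,\dots,t_r$ be the runs of $L_0(P),\dots,L_{h-1}(P)$, in this order.
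We call them \emph{tokens}. Their levels $\lev(t_j)$ are nondecreasing, and there are at most two tokens per level.

A \emph{segment} is a word $L_i(Y)\cdots L_{\tau-1}(Y)$ or $R_{\tau-1}(Y)\cdots R_i(Y)$ with $J=[i,\tau)$ dyadic.
It is identified by its side, by $J$, and by $\lambda_J(Y)$ or $\rho_J(Y)$. Its level is the level of its last letter.
By Lemma~\ref{lem:lists} and (G4), there are $\widetilde{\Oh}(n)$ distinct segments.

We give segments and letters \emph{definitions}. A definition is a sequence of $\Oh(\log n)$ \emph{items},
each of which is a segment or a power $x^m$.
\begin{itemize}
\item A segment is defined by its two halves or, if $|J|=1$, by its runs.
\item A letter first produced by a jump is defined by a segment of $A$, the old letter, and a segment of $B$.
\item Any other letter of positive level that the algorithm produces is defined by the runs of its block.
\item The letters $\lm_h$ and $\rmk_h$, for $h>0$, are defined by $\lm_0$ or $\rmk_0$ and $\Oh(\log n)$ segments of $T$.
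\end{itemize}
Every letter of positive level used in a definition was itself produced by the algorithm, so it has a definition.
There are $\widetilde{\Oh}(n)$ defined objects.

\begin{algorithm}[H]
\caption{$\alg{Scan}(\sigma,j)$: match the items $\sigma$ against $t_1\cdots t_j$, from the right}
\begin{algorithmic}[1]
\For{each item of $\sigma$ from right to left, as long as $j>0$}
  \If{the item is a segment $z$} $j\gets\alg{Match}(z,j)$
  \Else \Comment{the item is $x^m$}
    \If{$t_j=x^e$ with $e\le m$} $m\gets m-e$, \ $j\gets j-1$ \label{line:token} \EndIf
    \While{$m>0$ and $j>0$} $j\gets\alg{Match}(x,j)$, \ $m\gets m-1$ \EndWhile
  \EndIf
\EndFor
\State \Return $j$
\end{algorithmic}
\end{algorithm}

Here $\alg{Match}(z,j)$ fails unless $z$ has a definition and
\begin{equation}\label{eq:adm}
\lev(t_j)\le\lev(z)\le\lev(t_j)+\Delta .
\end{equation}
Otherwise it runs \alg{Scan} on the definition of $z$ and $j$. Its outcomes are memoised, and a failure makes the caller fail.

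By induction, if \alg{Scan} returns $j'>0$ then $\ex_0(\sigma)=\ex_0(t_{j'+1}\cdots t_j)$,
and if it returns $0$ then $\ex_0(\sigma)$ ends with $\ex_0(t_1\cdots t_j)$.
In particular a successful \alg{Match} decreases $j$.
Each $z$ satisfies~\eqref{eq:adm} for $\Oh(\Delta)$ values of $j$, so the inner loop has $\Oh(\Delta)$ iterations.
Hence all values of \alg{Match} together cost $\widetilde{\Oh}(n)$ steps, if a comparison of exponents counts as one step.

\begin{lemma}\label{lem:scan}
Suppose the pattern occurs, and let $S=u\,\core_h(P)\,v$ correspond to its leftmost occurrence.
Let $u'$ consist of the last $\min(|u|,2\Delta)$ letters of $u$, each taken as an item.
With high probability $\alg{Scan}(u',r)$ returns $0$.
\end{lemma}
\begin{proof}
The occurrences of letters in $\ex_0(S),\dots,\ex_h(S)$ form a forest.
The occurrence of the pattern places each token in this forest as a sequence of adjacent siblings, which we call \emph{token nodes}.
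A node is \emph{open} if it is neither a token node nor a descendant of one.
The nodes of level $h$ are open. A child of an open node is open or a token node.
Since tokens consist of visible letters, a hidden child of an open node is open.

The occurrence does not depend on the random bits.
So the gap at the right end of a token of level $a$ is fixed by the phases up to $a$.
It survives to level $a+\Delta+1$ with probability at most $(3/4)^\Delta$.
With high probability this happens for none of the at most $2H$ tokens, and we assume so.

Follow $\alg{Scan}(u,r)$ through the forest, ignoring memoisation. We maintain two invariants:
the current position is the right end of $t_j$, and only open nodes are replaced by their definitions.

Consider an item $x^m$ inside a definition, possibly after unfolding segments.
Its nodes are children of the defined open node, or of a node reached from it through hidden children.
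So their parent is open, and each of them is open or a token node.
Also, if $x$ is visible, the item is a whole run among the children of that parent.
There are two cases.
\begin{itemize}
\item The last copy of $x$ is a token node. Then it ends $t_j$, and all of $t_j$ lies in the item. Line~\ref{line:token} removes it.
The remaining copies are open, because no earlier token uses the letter $x$.
\item The last copy is open. Then it is a proper ancestor of the last node of $t_j$.
So its level exceeds the levels of $t_1,\dots,t_j$, line~\ref{line:token} does nothing, and all copies are open.
\end{itemize}
The letters of $u$ itself fall under the second case. Thus the invariants are preserved.

At each call $\alg{Match}(z,j)$, the last letter of $z$ is the last node of $t_j$ or an ancestor of it, with the same right end.
By our assumption on gaps, \eqref{eq:adm} holds.
If $z$ is a letter, it is a proper ancestor, so it has positive level and hence a definition.
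So no call fails, and the scan reaches $j=0$.

Each letter of $u$ that is examined is matched starting from a different token of level at least $h-\Delta$.
There are at most $2\Delta$ such tokens, so only $u'$ is examined.
\end{proof}

\subsection{Finding the candidates}
\begin{proof}[Proof of Theorem~\ref{thm:pm}]
We need $w_h(X)$ for every $X$ used in the derivation of $T$.
If $k(X)\le h$, it was computed by the main loop or is empty.
Otherwise we run \alg{Advance} on the dyadic splitting of $[0,h)$.
This adds at most $n$ direct calls of each length, which changes only the constants in Lemma~\ref{lem:count}.
Add two formal rules with empty middle words, which attach $\lm_h$ and $\rmk_h$ to $\core_h(T)$.

Let $d=4\Delta+2$. Using Lemma~\ref{lem:middle}, compute bottom-up the first $d$ and the last $d$ runs of each of these cores of level $h$.
For $X\to AB$, let $Z_X$ consist of the last $d$ runs of $\core_h(A)$, the word $w_h(X)$, and the first $d$ runs of $\core_h(B)$.
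This is a factor of $S$ with $\Oh(\Delta)$ runs.
Conversely, every factor of $S$ with at least two letters and at most $d$ runs occurs in some $Z_X$:
take the lowest nonterminal whose core contains the given occurrence.
This applies to $\core_h(P)$ together with its contexts of up to $2\Delta$ letters on each side.

In each $Z_X$ we list the occurrences of $\core_h(P)$ that contain an end of a run of $Z_X$ or lie within $2\Delta$ letters of one.
Since $\core_h(P)$ has at most two runs, there are $\Oh(\Delta^2)$ of them.
Any other occurrence lies inside one run together with both contexts,
and can be shifted to a listed occurrence without changing them.
For each listed occurrence we run \alg{Scan} on the at most $2\Delta$ preceding letters of $Z_X$,
and the symmetric procedure on the following letters. We accept if both return $0$ for some occurrence.
Acceptance implies~\eqref{eq:ends} and its mirror image, so the pattern occurs.
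If the pattern occurs, we accept with high probability by Lemma~\ref{lem:scan}.

All this takes $\widetilde{\Oh}(n)$ steps, and it remains to implement the comparisons of exponents.
Each has the form $m\ge e+c$. Here $0\le c=\Oh(\Delta)$,
and $e$ is $0$ or the exponent of a run of $\core_h(P)$ or of some $L_i(P)$ or $R_i(P)$. In particular $e\le E$.
Both $m$ and nonzero $e$ arise from $1$ by the $\widetilde{\Oh}(n)$ additions performed when adjacent runs are merged.
We record these additions and evaluate them with all values capped at $2^\kappa$.
We double $\kappa$ until $2^\kappa$ exceeds all the numbers $e+c$, which happens for some $\kappa=\Oh(\log(E+\Delta))$.
The capped values then answer every comparison correctly, and each operation on them takes $\Oh(\kappa)$ time.
The total is $n\log(2E)\log^{\Oh(1)}n$.
\end{proof}

\end{document}
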